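# Listing Even Cycles in Dense and Sparse Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the problem of listing all $t$ cycles of a fixed even length $2k$ in a graph with $n$ vertices and $m$ edges. Yuster and Zwick showed in 1997 that one such cycle can be found in $O(n^2)$ time. We show that, for every $k$, all of them can be listed in $O(n^2+t)$ time. Bounds of this form were known for cycles of length four and, up to logarithmic factors, six. For sparse graphs and $k\ge3$, we obtain $\widetilde O(m^{2-3/(2k)}+t)$ time. In particular, $6$-cycles can be listed in $\widetilde O(m^{3/2}+t)$ time, which matches the best combinatorial bound for detecting one. Our algorithms are deterministic and use linear space.

## 1 Introduction

Fix an integer $k\ge2$, and let $H$ be a simple undirected graph, called the *host*. There are three basic questions about the copies of the cycle $C_{2k}$ in $H$.

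1. *Detection:* decide whether there is a copy.
2. *Counting:* compute the number $t$ of copies.
3. *Listing:* output every copy exactly once.

Copies need not be induced. Listing is at least as hard as detection, and it needs time $t$ to write the output. The natural goal is therefore the detection time plus $O(t)$. Throughout, $\widetilde O$ suppresses polylogarithmic factors.

Even cycles are unusually easy to detect. Bondy and Simonovits [5] showed that a graph without $C_{2k}$ has $O(n^{1+1/k})$ edges. Yuster and Zwick [16] used related arguments to detect $C_{2k}$ in $O(n^2)$ time for every $k$. Their algorithm may stop as soon as a search meets a dense subgraph, because that subgraph contains a cycle. A listing algorithm has to continue. It must pay for the search with the cycles that it outputs, although many searches may meet the same cycles.

Listing $4$-cycles in $O(n^2+t)$ time is folklore. Jin, Vassilevska Williams and Zhou [9] listed $6$-cycles in $\widetilde O(n^2+t)$ time. To our knowledge, whether this is possible for longer even cycles has remained open.

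The gap between detection and listing is also present in sparse hosts. Dahlgaard, Knudsen and Stöckel [7] detect $C_{2k}$ in $O(m^{2k/(k+1)})$ time, whereas the method of Alon, Yuster and Zwick [2] lists in $\widetilde O(m^{2-1/k}+t)$ time. Jin and Xu [10] and Abboud, Khoury, Leibowitz and Safier [1] closed the gap for $4$-cycles. For $6$-cycles, Vassilevska Williams and Westover [15] obtained $\widetilde O(m^{8/5}+t)$, against $O(m^{3/2})$ for detection. The best general bound that we know of is $\widetilde O(m^{2-(k+1)/(k^2+1)}+t)$, due to Nakos, Ngo and Panayi [14].

### 1.1 Connection to matched tree decompositions

Our analysis resembles an idea of Komarath, Kumar, Mishra and Sethia [11]. If the vertices in each bag of a tree decomposition are paired up by edges of the pattern, then the table entries of the dynamic program are tuples of host *edges*. They call such decompositions *matched*, and obtain one from an arbitrary decomposition by giving partners to the unmatched vertices. They use this idea, and its analogue for elimination trees, to count short cycles and paths in sparse hosts.

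The cycle $v_0v_1\dots v_{2k-1}$ has a decomposition with bags $\{v_0,v_i,v_{i+1}\}$, in which only the root $v_0$ lacks a partner. A relevant table entry consists of a host vertex $b$ and a host edge $ww'$, where $w$ is within distance $k-1$ of $b$. We fill in this table one root at a time, so the task is to bound its size.

Our bound can be viewed as matching the root, but only in the analysis. Suppose that every root has $\beta$ possible partners in a set $A$. Each entry $(b,ww')$ then gives $\beta$ matched entries $(ab,ww')$. If we forget $b$, there are at most $2m|A|$ possibilities for what remains. So either the table is small, or many matched entries coincide once $b$ is forgotten. We show that the coincidences produce enough distinct $2k$-cycles to pay for the entries.

### 1.2 Our findings

Table 1 summarizes the algorithms. They are deterministic and do not use fast matrix multiplication. Space does not include the output, which is written to a stream.

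| Pattern | Earlier listing time | This paper | Space |
|---|---|---|---|
| $C_6$ | $\widetilde O(n^2+t)$ [9] | $O(n^2+t)$ | $O(n+m)$ |
| $C_{2k}$, $k\ge4$ | no $\widetilde O(n^2+t)$ bound | $O(n^2+t)$ | $O(n+m)$ |
| $C_6$ | $\widetilde O(m^{8/5}+t)$ [15] | $\widetilde O(m^{3/2}+t)$ | $O(m)$ |
| $C_8$ | $\widetilde O(m^{29/17}+t)$ [14] | $\widetilde O(m^{13/8}+t)$ | $O(m)$ |
| $C_{2k}$, $k\ge3$ | $\widetilde O(m^{2-(k+1)/(k^2+1)}+t)$ [14] | $\widetilde O(m^{2-3/(2k)}+t)$ | $O(m)$ |

*Table 1: Algorithms for listing even cycles.*

**Matching the root.** Call two vertices *close* if their distance is at most $k-1$. For a vertex set $B$, let $t(B)$ be the number of $2k$-cycles that meet $B$. Both algorithms rest on the following structural theorem.

> **Theorem 1.** Let $H$ have maximum degree at most $D$. Let $A,B\subseteq V(H)$, and suppose that every vertex of $B$ has at least $\beta\ge1$ neighbours in $A$, where $\beta$ is an integer. Then the close pairs $(b,w)\in B\times V(H)$ can be divided into *charged* and *free* pairs so that:
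>
> 1. there are $O(t(B)/D)$ charged pairs;
> 2. for every $w$, there are $O(D|A|/\beta^2)$ free pairs $(b,w)$.

**Dense host graphs.** The first application extends the theorem of Yuster and Zwick from detection to listing, without any logarithmic loss.

> **Theorem 2.** For every fixed $k\ge2$, all $2k$-cycles of an $n$-vertex graph can be listed in $O(n^2+t)$ time and $O(n+m)$ space. Moreover, for every $s\le t$, the first $s$ cycles are output within $O(n^2+s)$ time.

**Sparse host graphs.** The second application improves the exponent of [14] for every $k\ge3$. For large $k$, the saving over $m^2$ in the exponent grows from about $1/k$ to $3/(2k)$.

> **Theorem 3.** For every fixed $k\ge3$, all $2k$-cycles of an $m$-edge graph can be listed in $\widetilde O(m^{2-3/(2k)}+t)$ time and $O(m)$ space. In particular, all $6$-cycles can be listed in $\widetilde O(m^{3/2}+t)$ time.

This closes the gap for $6$-cycles. It is shown in [7] that combinatorial detection of $C_6$ in $O(m^{3/2-\varepsilon})$ time would give a truly subcubic combinatorial algorithm for Boolean matrix multiplication. For $k\ge4$, Theorem 3 falls short of the detection exponent $2-2/(k+1)$, and we leave that gap open.

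### 1.3 Related work

Closing a zigzag path through two branches of a breadth-first tree is a classical way to find an even cycle [5, 8]. Morris and Saxton [13] prove supersaturation by counting many cycles built in a similar way. The listing algorithms of [14, 15] use supersaturation in unbalanced bipartite graphs. Theorem 1 differs in that it bounds close *pairs* rather than walks, so a pair joined by many paths is paid for only once.

Processing vertices by decreasing degree, and bounding the resulting walks through matrix norms, come from [7]. Lemma 5 below is a special case of known results on acyclic queries with disequalities [3]. We include a proof, which uses Monien's representative families [12]. Bringmann and Gorbachev [6] study listing when the vertices of the host are coloured by the pattern. Our arguments use the absence of such colours.

## 2 Preliminaries

All hidden constants depend only on $k$. We assume that the input has no isolated vertices, so $n\le2m$.

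**Definition 4.** The *volume* of a vertex $b$ in $H$ is
$$\operatorname{vol}_H(b)=\sum_{w\text{ close to }b}\deg_H(w).$$

Deleting vertices from $H$ cannot increase a volume.

In the analysis we fix one shortest path between any two vertices of a component. Number the edges $e_1,\dots,e_m$ and give $e_i$ length $1+2^{-i}$. Distinct edge sets have distinct lengths, and the total perturbation is less than $1$. The path of minimum length between two vertices is therefore unique, and it has the minimum number of edges. We call it *canonical*.

Subpaths of canonical paths are canonical. Hence the canonical paths from a vertex $u$ form a tree $T_u$ rooted at $u$. A *branch at $u$* consists of a child of $u$ in $T_u$ and all its descendants. Distances always refer to numbers of edges.

For a matrix $M$, we write $\|M\|$ for its operator norm with respect to the Euclidean norm. We use the Schur test: if $M$ is symmetric and nonnegative, and $Mf\le cf$ entrywise for some positive vector $f$, then $\|M\|\le c$.

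### 2.1 Representation of graphs and elimination of a vertex

We work on a word RAM with $O(\log n)$-bit words. The host is stored in doubly linked adjacency lists with cross pointers, so a vertex can be deleted in time proportional to its degree. Work arrays indexed by vertices are allocated once and cleaned after each use.

To *eliminate* $b$ means to output all $2k$-cycles through $b$ in the current graph and then delete $b$. If we eliminate vertices until no edge is left, every cycle is output exactly once.

**Lemma 5.** A vertex $b$ can be eliminated from a graph $H$ in $O(1+\operatorname{vol}_H(b)+t(\{b\}))$ time and linear space. The first $s$ cycles are output within $O(\operatorname{vol}_H(b)+s)$ time.

*Proof.* Every edge of a $2k$-cycle through $b$ has an endpoint close to $b$. We collect all edges with such an endpoint by breadth-first search, and work in the graph that they form. It has at most $\operatorname{vol}_H(b)$ edges.

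We need two operations on a list $\mathcal F$ of sets of size at most $2k$. Each takes a parameter $q\le2k$ and $O(1+|\mathcal F|)$ time.

*(i) Compression.* We find a sublist of constant size with the following property: if a set $S$ with $|S|\le q$ avoids some member of $\mathcal F$, then it avoids some member of the sublist. Keep any member $F$. If $q>0$, then for each $z\in F$ recurse, with parameter $q-1$, on the members that do not contain $z$. Either $S$ avoids $F$, or it contains some $z\in F$ and the recursion for $z$ handles $S\setminus\{z\}$.

*(ii) Indexing.* We prepare to list the members that avoid a query set $S$ with $|S|\le q$, in time linear in one plus their number. Call $z$ *popular* if it lies in more than $|\mathcal F|/(4k)$ members. At most $8k^2$ elements are popular. If $q>0$, then for each popular $z$ index the members that do not contain $z$, with parameter $q-1$. If a query $S$ contains a popular $z$, pass $S\setminus\{z\}$ to the index for $z$. Otherwise at least half of the members avoid $S$, and we scan the whole list.

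Identify a path ending at $b$ with its set of vertices other than $b$. For $u\ne b$ and $1\le\ell\le2k-1$, we compute a constant-size list $\mathcal R_\ell(u)$ of $u$–$b$ paths of length $\ell$. It satisfies the following: if some such path avoids a set $S$ with $|S|\le2k-1-\ell$, then some member of $\mathcal R_\ell(u)$ avoids $S$.

The case $\ell=1$ is immediate. For $2\le\ell\le2k$ and any vertex $u$, let $\mathcal F_\ell(u)$ be the concatenation of the lists $\mathcal R_{\ell-1}(u')$ over the neighbours $u'\ne b$ of $u$. To obtain $\mathcal R_\ell(u)$, take the members of $\mathcal F_\ell(u)$ that avoid $u$, add $u$ to each, and compress. Correctness follows by applying the property of $\mathcal R_{\ell-1}(u')$ to $S\cup\{u\}$. We also index every $\mathcal F_\ell(u)$. All this takes linear time.

Now grow paths $b=v_0,v_1,\dots,v_{2k-1}$ by backtracking. Given $v_0,\dots,v_i$, query $\mathcal F_{2k-i}(v_i)$ with $S=\{v_1,\dots,v_i\}$. The answers start at exactly those neighbours $u'$ through which the path can be completed to a $2k$-cycle. Each such $u'$ occurs $O(1)$ times. We extend the path by $u'$ only when the answer is the first member of $\mathcal R_{2k-i-1}(u')$ that avoids $S$.

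The search has no dead ends and meets each cycle once in each direction. We output a cycle on its first visit, that is, when $v_{2k-1}$ has not yet been used as $v_1$. Completed queries take time proportional to the number of cycles output. At most $2k$ queries are unfinished at any moment, and each scans $O(\operatorname{vol}_H(b))$ sets. ∎

## 3 Matching the root

This section proves the structural theorem and derives the algorithm for dense hosts from it.

**Theorem 1 (restated).** *Let $H$ have maximum degree at most $D$, and let every vertex of $B$ have at least $\beta$ neighbours in $A$. Then the close pairs in $B\times V(H)$ can be divided into $O(t(B)/D)$ charged pairs and free pairs, so that for every $w$ there are $O(D|A|/\beta^2)$ free pairs $(b,w)$.*

*Proof.* We may assume that $B\ne\emptyset$, so $\beta\le D$ and $\beta\le|A|$. Counting edges gives $|B|\le D|A|/\beta$. If $\beta<8k^2$, we can therefore declare all pairs free. Assume from now on that $\beta\ge8k^2$, and put $K=D/\beta\ge1$.

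For each $b\in B$, choose exactly $\beta$ neighbours $a\in A$, and call the ordered pairs $(b,a)$ *links*.

For a vertex $u$ and $1\le i\le k-1$, form a bipartite graph as follows. Its left side consists of the vertices of $B$ at distance exactly $i$ from $u$. Its right side is a separate copy of $A$, and its edges are the links. Apply the following rules, in any order, for as long as possible.

- **(R1)** Delete a left vertex that has fewer than $\beta/(2k)$ remaining links.
- **(R2)** Delete a right vertex if all but at most $K+k$ of its remaining links come from some $k$ or fewer branches at $u$.

We call this process the *peeling at $(u,i)$*. Let $C(u,i)$ be the set of left vertices that survive it.

Consider a close pair $(b,w)$ at distance $j$, with canonical path $b=u_0,u_1,\dots,u_j=w$. Declare it *charged* if $b\in C(u_i,i)$ for some $1\le i\le j$, and *free* otherwise.

**Claim 6.** For every $1\le i\le k-1$, we have $\sum_u|C(u,i)|=O(t(B)/D^{k-i})$.

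*Proof.* Put $r=k-i$. Fix $u$ and $b_1\in C(u,i)$, and let $P$ be the canonical path from $u$ to $b_1$. We build a path $b_1,a_1,b_2,\dots,a_r,b_{r+1}$ along links that survive the peeling at $(u,i)$. For $s=1,\dots,r$, we make two choices.

- Choose $a_s$ linked to $b_s$, outside $P$ and different from all vertices chosen earlier. At most $2k$ vertices are excluded. Since (R1) does not apply to $b_s$, there are at least $\beta/(2k)-2k\ge\beta/(4k)$ choices.
- Choose $b_{s+1}$ linked to $a_s$, outside the branches at $u$ that contain $b_1,a_1,\dots,a_s$, and different from $b_2,\dots,b_s$. At most $s+1\le k$ branches and $k$ further vertices are excluded. Since (R2) does not apply to $a_s$, there are at least $K$ choices.

All the chosen vertices are distinct, and only $b_1$ lies on $P$.

Let $P'$ be the canonical path from $u$ to $b_{r+1}$. Apart from $u$, it lies in a branch that contains no vertex of $P$ and none of $a_1,\dots,a_r$. It also avoids $b_2,\dots,b_r$, because its only vertex at distance $i$ from $u$ is $b_{r+1}$. Thus $P$, the chosen path and $P'$ form a cycle of length $2i+2r=2k$ that meets $B$.

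For fixed $i$, all the choices are determined by the cycle, the position of $u$ on it, and a direction. Each cycle therefore arises at most $4k$ times. Since $\beta K=D$,
$$\sum_u|C(u,i)|\left(\frac{D}{4k}\right)^{k-i}\le4k\,t(B).\qquad\triangleleft$$

A charged pair at distance $j$ is determined by an index $i\le j$, a pair $(b,u)$ with $b\in C(u,i)$, and a walk of length $j-i$ from $u$. There are at most $D^{j-i}\le D^{k-1-i}$ such walks. Claim 6 now shows that there are $O(t(B)/D)$ charged pairs.

**Claim 7.** For every $w$ and $0\le j\le k-1$, there are $O(K|A|/\beta)$ free pairs $(b,w)$ at distance $j$.

*Proof.* For $j=0$ there is at most one pair, and $K|A|/\beta\ge1$. Let $j\ge1$, and let $F$ be the set of vertices $b$ in question.

Take $b\in F$, with canonical path $b=u_0,\dots,u_j=w$. For each $1\le i\le j$, rule (R1) deletes $b$ in the peeling at $(u_i,i)$. Call a link of $b$ *lost* if, in one of these $j$ peelings, it is still present when $b$ is deleted. Fewer than $j\beta/(2k)$ links of $b$ are lost. So at least $\beta/2$ are not lost, and we call these links *kept*.

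Fix $a\in A$, and let $F_a$ be the set of $b\in F$ such that $(b,a)$ is a kept link. The vertices of $F_a$ have depth $j$ in $T_w$. Let $N_i$ be the largest number of them in the subtree of a vertex of depth $j-i$. Then $N_0\le1$.

Let $u$ have depth $j-i$ in $T_w$, where $i\ge1$, and let $b\in F_a$ be a descendant of $u$. In the peeling at $(u,i)$, the link $(b,a)$ disappeared before $b$ was deleted. Hence it was present when (R2) deleted $a$. It follows that all but at most $K+k$ of these descendants lie in at most $k$ branches at $u$.

The path in $T_w$ from $u$ to such a descendant is canonical. Two descendants in the same branch at $u$ therefore lie below the same child of $u$ in $T_w$. Consequently
$$N_i\le kN_{i-1}+K+k,$$
and so $|F_a|=N_j=O(K)$. Counting kept links gives
$$|F|\,\beta/2\le\sum_{a\in A}|F_a|=O(K|A|).\qquad\triangleleft$$

Summing Claim 7 over $j$ and substituting $K=D/\beta$ completes the proof. ∎

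**Corollary 8.** Under the hypotheses of Theorem 1, if $H$ has at most $m$ edges, then
$$\sum_{b\in B}\operatorname{vol}_H(b)=O\!\left(\frac{mD|A|}{\beta^2}+t(B)\right).$$

*Proof.* A close pair $(b,w)$ contributes $\deg(w)$ to the sum. For charged pairs use $\deg(w)\le D$. For free pairs use $\sum_w\deg(w)\le2m$. ∎

### 3.1 Listing in dense host graphs

**Theorem 2 (restated).** *All $2k$-cycles can be listed in $O(n^2+t)$ time and $O(n+m)$ space, and the first $s$ of them within $O(n^2+s)$ time.*

*Proof.* We run Algorithm 1.

> **Algorithm 1: LIST-BY-DEGREE**
>
> For $D=2^{\lceil\log_2n\rceil},\dots,4,2,1$:
>
> 1. Let $B_D$ be the set of vertices whose current degree exceeds $D/2$.
> 2. Eliminate the vertices of $B_D$ one after another.

Let $H_D$ be the graph at the start of phase $D$, and let $m_D$ be its number of edges. By induction, $H_D$ has maximum degree at most $D$. No edge remains after the last phase, so the algorithm is correct.

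The cycles output in phase $D$ are exactly the cycles of $H_D$ that meet $B_D$. Let $t_D$ be their number. Apply Corollary 8 to $H_D$ with $A=V(H_D)$, $B=B_D$ and $\beta=\lfloor D/2\rfloor+1$. By Lemma 5, the phase takes time
$$O(n+n\,m_D/D+t_D).$$

Every edge of $H_D$ disappears when a vertex of some $B_{D'}$ with $D'\le D$ is deleted. That vertex has degree at most $D'$. Hence
$$\sum_D\frac{m_D}{D}\le\sum_{D'}|B_{D'}|\sum_{D\ge D'}\frac{D'}{D}\le2n.$$
Since $\sum_Dt_D=t$, the total time is $O(n^2+t)$. The space used by one elimination is reused by the next.

Finally, interrupt the algorithm in phase $D$ at its $s$-th output. Let $B'\subseteq B_D$ be the set of vertices already eliminated. Every cycle of $H_D$ that meets $B'$ has been output. The same calculation, with $B'$ in place of $B_D$, bounds all completed work by $O(n^2+s)$. The unfinished elimination adds $O(m+s)$ by Lemma 5. ∎

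## 4 Sparse host graphs

We use Theorem 1 twice in this section. First it lets us eliminate vertices cheaply until the adjacency matrix has small norm. Then it gives a better bound for the first and last steps of each remaining search.

Let $k\ge3$, and put
$$\Delta=m^{3/(2k)},\qquad \lambda=\Delta^{2/3}=m^{1/k}.$$
Our target is $m^2/\Delta$, which equals $m\Delta\lambda^{k-3}$.

**Theorem 3 (restated).** *All $2k$-cycles can be listed in $\widetilde O(m^2/\Delta+t)$ time and $O(m)$ space.*

*Proof.* We run Algorithm 2.

> **Algorithm 2: LIST-SPARSE**
>
> 1. Eliminate all vertices whose initial degree exceeds $\Delta$. Record the degree $d(v)$ of every remaining vertex.
> 2. For each power of two $\alpha$ with $1\le\alpha\le\Delta$, let $A$ be the set of remaining vertices with $d(v)\ge\alpha$. Let $B$ be the set of vertices with at least $\lceil\Delta/\sqrt\alpha\rceil$ neighbours in $A$. Eliminate the vertices of $B$.
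> 3. Run Algorithm 1 on the remaining graph.

Correctness and the space bound follow from Lemma 5. Computing degrees and the sets used by the algorithm takes $\widetilde O(m)$ time. It remains to bound the sum of the volumes of the eliminated vertices.

Step 1 eliminates at most $2m/\Delta$ vertices, each of volume at most $2m$.

In each round of Step 2, we have $|A|\le2m/\alpha$. Apply Corollary 8 to the graph at the start of the round, with $D=\Delta$ and $\beta=\lceil\Delta/\sqrt\alpha\rceil$. It bounds the sum of the volumes by
$$O\!\left(m\Delta\cdot\frac{m}{\alpha}\cdot\frac{\alpha}{\Delta^2}+t\right)=O(m^2/\Delta+t).$$
There are $O(\log m)$ rounds.

Lemma 9 below shows that the graph left for Step 3 has an adjacency matrix of norm $\widetilde O(\lambda)$. The same is true of all its subgraphs. Lemma 10 then bounds the sum of the volumes in each of the $O(\log m)$ phases of Algorithm 1 by $\widetilde O(m^2/\Delta+t)$. ∎

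**Lemma 9.** After Step 2, the adjacency matrix has norm $\widetilde O(\lambda)$.

*Proof.* Ignore isolated vertices, so that $1\le d(v)\le\Delta$ for every $v$. For each $\alpha$, every remaining vertex $v$ has fewer than $\Delta/\sqrt\alpha$ neighbours $u$ with $d(u)\ge\alpha$. Grouping the neighbours by the condition $\alpha\le d(u)<2\alpha$ gives
$$\sum_{u\in N(v)}\sqrt{d(u)}\le\sum_\alpha\sqrt{2\alpha}\cdot\frac{\Delta}{\sqrt\alpha}=\widetilde O(\Delta).\tag{1}$$

Let $f(v)=\sqrt{\min\{d(v),\lambda\}}$. If $d(v)\le\lambda$, then
$$\sum_{u\in N(v)}f(u)\le d(v)\sqrt\lambda\le\lambda f(v).$$
If $d(v)>\lambda$, then $\Delta=\lambda f(v)$, and (1) bounds the same sum by $\widetilde O(\lambda)f(v)$. The Schur test proves the lemma. ∎

### 4.1 The two ends of a search

Bounding all $k-1$ steps of a search by Lemma 9 would give $\widetilde O(m\lambda^{k-1})$, which is too large. The next lemma replaces two of the factors $\lambda$ by $\sqrt\Delta$.

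**Lemma 10.** Let $H$ have at most $m$ edges, at most $t$ cycles of length $2k$, and maximum degree at most $D$, where $D$ is a power of two. Suppose that its adjacency matrix $M$ has norm $\widetilde O(\lambda)$. If $B$ is the set of vertices of degree more than $D/2$, then
$$\sum_{b\in B}\operatorname{vol}_H(b)=\widetilde O(m^2/\Delta+t).$$

*Proof.* Assume that $B\ne\emptyset$, and discard isolated vertices. For each power of two $d\le D$, let $V_d$ be the class of vertices with degree in $(d/2,d]$. Then $|V_d|\le4m/d$ and $B=V_D$. Let $\mathbf d$ be the vector of degrees, and let $\mathbf 1_B$ be the indicator vector of $B$. We have
$$\|\mathbf 1_B\|\,\|\mathbf d\|\le\sqrt{4m/D}\,\sqrt{2mD}=O(m).\tag{2}$$

We must bound the sum of $\deg(w)$ over the close pairs $(b,w)$ with $b\in B$. The pairs at a distance $j\le k-2$ contribute at most
$$\mathbf 1_B^{\mathsf T}M^j\mathbf d=\widetilde O(m\lambda^{k-2})=\widetilde O(m^{2-2/k}),$$
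which is within the bound. It remains to treat the pairs at distance $k-1$.

Call a nonempty vertex set $Y$ *rich* if there are a set $A$ and an integer $\beta\ge1$ such that every vertex of $Y$ has at least $\beta$ neighbours in $A$, and
$$\frac{|A|}{\beta^2}\le\frac{|Y|}{\Delta}.$$
Within each class $V_d$, choose a maximal family of pairwise disjoint rich sets. Let $R$ be the union of all the chosen sets, and let $X=V(H)\setminus R$. These sets are used only in the analysis. A cycle meets at most $2k$ of them, so
$$\sum_Yt(Y)\le2kt.\tag{3}$$

We divide the pairs $(b,w)$ into three cases.

*Case 1: $b\in R$.* For a chosen set $Y\subseteq V_D$, Corollary 8 gives
$$\sum_{b\in Y}\operatorname{vol}_H(b)=O(mD|Y|/\Delta+t(Y)).$$
By (3) and $|V_D|\le4m/D$, these terms sum to $O(m^2/\Delta+t)$.

*Case 2: $w\in R$.* Let $Y\subseteq V_d$ be a chosen set. Apply Theorem 1 with $Y$ as the set of roots, and consider the close pairs $(w,b)\in Y\times B$. The charged pairs contribute $O(t(Y))$, since $\deg(w)\le D$. The number of free pairs is
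$$O(|B|\cdot D|Y|/\Delta)=O(m|Y|/\Delta),$$
and each contributes at most $d$. Summing over the chosen sets in $V_d$, the free pairs contribute $O(m\,d\,|V_d|/\Delta)=O(m^2/\Delta)$. There are $O(\log m)$ classes. By (3), this case contributes $\widetilde O(m^2/\Delta+t)$.

*Case 3: $b,w\in X$.* Let $M_X$ be obtained from $M$ by setting all rows outside $X$ to zero. We first show that
$$\|M_X\|=\widetilde O(\sqrt\Delta).\tag{4}$$

Fix a set $A$, a class $V_d$ and an integer $\beta\ge1$. The vertices of $X\cap V_d$ with at least $\beta$ neighbours in $A$ do not form a rich set, by maximality. So there are at most $\Delta|A|/\beta^2$ of them. Group the vertices of $X$ by their class and by the power of two $\beta$ such that their number of neighbours in $A$ lies in $[\beta,2\beta)$. This gives
$$\|M_X\mathbf 1_A\|^2\le\sum_d\sum_\beta(2\beta)^2\,\frac{\Delta|A|}{\beta^2}=\widetilde O(\Delta|A|).\tag{5}$$

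We pass from indicator vectors to arbitrary vectors by a standard decomposition into level sets (compare [4]). As $M_X$ is nonnegative, it suffices to consider a nonnegative unit vector $z$. Let $N\le2m$ be the number of vertices.

The entries of $z$ that are at most $N^{-2}$ contribute at most $1$ to $\|M_Xz\|$, because $\|M_X\|\le N$. The other entries lie in $O(\log m)$ sets
$$Z_s=\{v:2^{-s}<z_v\le2^{1-s}\},$$
and $|Z_s|\le4^s$. By (5),
$$\|M_Xz\|\le1+\sum_s2^{1-s}\|M_X\mathbf 1_{Z_s}\|=\widetilde O(\sqrt\Delta).$$
This proves (4).

Every pair in Case 3 is joined by a walk of length $k-1\ge2$ with both ends in $X$. By (2) and (4), these pairs contribute at most
$$\mathbf 1_B^{\mathsf T}\,M_X\,M^{k-3}\,M_X^{\mathsf T}\,\mathbf d=\widetilde O(m\Delta\lambda^{k-3})=\widetilde O(m^2/\Delta).$$
The three cases cover all remaining pairs. ∎

**Remark 11.** For $k=3$, the factor $M^{k-3}$ is absent, which is why we reach the detection exponent. For $k\ge4$, reaching it by this argument would require the bound $\sqrt\Delta$ on the middle steps as well, with $\Delta=m^{2/(k+1)}$. Lemma 9 gives only $\Delta^{2/3}$.
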